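\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\tilde}{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Global controllability of wave maps on the circle in optimal time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study wave maps from the circle to a complete Riemannian manifold, with a control acting on a measurable set $\omega$ of positive measure. We prove that all homotopic pairs of finite energy states can be joined in time $T$ if and only if $T$ exceeds the length of the longest arc that $\omega$ misses. In particular the control time depends neither on the energy nor on the target. For compact targets with finite fundamental group, such as $\Sp^k$ with $k\ge2$, the cost of the control is linear in the size of the states at all energies. This bound is optimal, and it fails for some compact targets with infinite fundamental group.
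\end{abstract}
\maketitle

\section{Introduction}

\subsection{Wave maps on the circle}
Let $N$ be a smooth, connected, complete Riemannian manifold of positive dimension, without boundary. We embed it isometrically in some $\R^n$ and write $P(p)$ for the orthogonal projection onto $T_pN$. Let $\T=\R/2\pi\Z$. Subsets of $\T$ and functions on $\T$ are identified with their periodic lifts. For a map $\phi(t,x)$ with values in $N$, set
\[
\tau(\phi):=D_t\phi_t-D_x\phi_x=P(\phi)(\phi_{tt}-\phi_{xx}),
\]
where $D$ is the covariant derivative. Wave maps are the solutions of $\tau(\phi)=0$. In one space dimension they exist globally for large data, see Gu \cite{Gu} and Keel--Tao \cite{KT}.

A \emph{state} is a pair $U=(\phi_0,\dot\phi_0)$, where $\phi_0\in H^1(\T;N)$ and $\dot\phi_0$ is an $L^2$ tangent field along $\phi_0$. Its energy is
\[
E(U)=\int_\T|\partial_x\phi_0|^2+|\dot\phi_0|^2\,dx .
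\]
We write $\phi[t]=(\phi,\phi_t)(t,\cdot)$. Two states are \emph{homotopic} if their first components are freely homotopic loops.

\subsection{The control problem}
Given a measurable set $\omega\subset\T$ of positive measure, we consider
\begin{equation}\label{eq:main}
\tau(\phi)=\one_\omega P(\phi)f,\qquad \phi[0]=U_0 .
\end{equation}
For each $f\in L^2((0,T)\times\T;\R^n)$ there is a unique solution in the usual class, which is recalled in Section~\ref{sec:prelim}. We say that $f$ \emph{steers $U_0$ to $U_1$} in time $T$ if $\phi[T]=U_1$. Solutions are continuous, so this forces the two states to be homotopic.

The problem was introduced by Krieger and Xiang \cite{KX}, with the opposite sign for $f$. They proved controllability in large time for $N=\Sp^k$ and energies below $2\pi$, and conjectured that homotopy is the only obstruction in general. Coron, Krieger and Xiang removed the energy restriction for spheres \cite{CKX1}, and then proved the conjecture for compact orientable targets \cite{CKX2}. In these works $\omega$ is open. The proofs first let a damping term act, and the resulting control time depends on a bound for the energy. A time independent of the data was obtained in two cases. For $N=\Sp^1$ the equation becomes linear, and the sharp time is found in \cite{CKX1}. Between homotopic closed geodesics at rest, the time $6\pi$ suffices \cite{CKX2}.

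The following question is raised in \cite[(Q3)]{CKX1} and in \cite[Further directions, (iv)]{CKX2}. It is the analogue for wave maps of a problem of Dehman, Lebeau and Zuazua \cite{DLZ} on semilinear waves.

\smallskip
\noindent{\bf Question 1:} \emph{Can all homotopic states be joined in a uniform time, and what is the optimal time?}
\smallskip

Below the energy threshold, \cite{KX} also gives a linear estimate for the control. This suggests a second question.

\smallskip
\noindent{\bf Question 2:} \emph{Does the cost of the control remain linear for large states?}

\subsection{Main results and outline of the proofs}
Define
\[
T_\omega:=\sup\{|I|:\ I\subset\R\text{ an interval},\ |I\cap\omega|=0\}\in[0,2\pi).
\]
If $\omega$ is open, this is the length of the longest arc in $\T\setminus\omega$.

\begin{theorem}[Global exact controllability in optimal time]\label{thm:time}
Let $N$ be complete, let $\omega$ be measurable with $|\omega|>0$, and let $T>0$.
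\begin{itemize}
\item[(i)] If $T>T_\omega$, then for any homotopic states $U_0,U_1$ there is a control $f\in C([0,T];L^2(\T))$ that steers $U_0$ to $U_1$ in time $T$.
\item[(ii)] If $T\le T_\omega$, then no control steers $(p,0)$ to $(q,0)$ in time $T$, for any two distinct points $p,q\in N$.
\end{itemize}
\end{theorem}

To estimate the control we need a notion of size for a pair of homotopic states. For a path $\gamma$, let $\ell[\gamma]$ be the least length of a path homotopic to $\gamma$ with fixed endpoints. Let $d(U_0,U_1)$ be the infimum of $\ell[\Phi(\cdot,x)]$ over all $x\in\T$ and all homotopies $\Phi$ between the two loops. If $N$ is simply connected, or if $N=\Sp^1$, this is the distance between the images of the loops. Set
\[
\Lambda(U_0,U_1):=E(U_0)^{1/2}+E(U_1)^{1/2}+d(U_0,U_1).
\]

\begin{theorem}[Linear cost]\label{thm:cost}
Let $N$ be compact, $T>T_\omega$ and $M>0$. If $\Lambda(U_0,U_1)\le M$, the control in Theorem~\ref{thm:time} can be chosen so that
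\begin{equation}\label{eq:cost}
\sup_{0\le t\le T}\|f(t)\|_{L^2(\T)}\le C\,\Lambda(U_0,U_1),
\end{equation}
with $C=C(N,\omega,T,M)$. If $\pi_1(N)$ is finite, then $C$ does not depend on $M$.
\end{theorem}

\begin{theorem}[Lower bounds for the cost]\label{thm:lower}
\leavevmode
\begin{itemize}
\item[(i)] If $E(U_0)=0$ and $f$ steers $U_0$ to $U_1$ in time $T$, then $\Lambda(U_0,U_1)\le C_T\|f\|_{L^1_tL^2_x}$.
\item[(ii)] There are a compact three-manifold $N$, a state $U_0$, and states $U_R$ homotopic to $U_0$ with $\Lambda(U_0,U_R)=\sqrt{5\pi}\,R$ for all $R>0$, such that every control steering $U_0$ to $U_R$ in time $T$ satisfies
\[
\|f\|_{L^1_tL^2_x}\ge(\pi R^3/T)^{1/2}.
\]
\end{itemize}
\end{theorem}

The proof of Theorem~\ref{thm:time} uses neither stabilization nor an observability inequality. We fix finitely many density points of $\omega$, with consecutive distances less than $T$, and proceed in three steps.
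\begin{itemize}
\item In a short time, \emph{absorbing layers} bring the map to rest near each of these points. A layer cancels one of the two characteristic derivatives of $\phi$ exactly, using a force that is linear in a parallel field.
\item Between consecutive points we solve the free equation with $x$ as the evolution variable. The data for this problem contain a path that can be chosen freely. We use it to match the homotopy classes on neighbouring intervals.
\item It remains to cross a thin vertical strip around each point. Further layers turn the data on its two sides into Lipschitz travelling waves, and a homotopy joins these. The resulting force is then moved onto $\omega$, one small characteristic square at a time.
\end{itemize}

The second step adapts a classical method for one-dimensional hyperbolic control, found in Cirin\`a \cite{Ci} and Li--Yu \cite{LY}. Exchanging $t$ and $x$ is also central in Zuazua \cite{Zu} and in the propagation of smallness of \cite{KX}. The method applies to large data here because $|\phi_t\pm\phi_x|$ are conserved along characteristics, as observed by Pohlmeyer \cite{Po}. The subdivision argument in Lemma~\ref{lem:homotopy} goes back to Gromov \cite{Gr}. Theorem~\ref{thm:lower}(ii) rests on the cubic isoperimetric inequality of the Heisenberg group, see \cite[Chapter 8]{Ep}. For the linear wave equation on $\T$, observability from measurable sets is studied by Niu, Wang and Xiang \cite{NWX}.

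\subsection{Comments on the results}
For $\Sp^k$ with $k\ge2$, Theorems~\ref{thm:time} and~\ref{thm:cost} give the conclusion of \cite[Theorem 1.1]{KX} at every energy, in optimal time, and with a constant independent of the energy. The estimate in \cite{KX} is stated without the term $d$. That term is needed, since the zero control does not join distinct constant states.

If $\omega$ is open, our controls are supported in a compact subset of $\omega$. If $T_\omega=0$, which happens for dense open sets of arbitrarily small measure, we obtain global controllability in arbitrarily small time.

Completeness is necessary when $T_\omega>0$. On an incomplete target, choose a geodesic $\gamma$ that ceases to exist before time $\min(T,T_\omega/2)$. Any solution issued from $(\gamma(0),\gamma'(0))$ equals $\gamma(t)$ at the midpoint of a longest uncontrolled arc, so it cannot reach time $T$.

We do not determine the growth of the cost for a general target with infinite fundamental group.

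\section{Exact controllability for $T>T_\omega$}

This section proves Theorem~\ref{thm:time}(i) and Theorem~\ref{thm:cost}. Section~\ref{sec:strategy} reduces them to three propositions. Section~\ref{sec:prelim} treats the Cauchy problem, and the propositions are proved in Sections~\ref{sec:p1}--\ref{sec:p3}. Constants may depend on $\omega$ and $T$, and any other dependence is indicated.

\subsection{Strategy of the construction}\label{sec:strategy}
Fix $T_\omega<T_1<T_2<T$. Every interval of length $T_1$ contains a point of $\omega$ that is a Lebesgue density point of $\omega$. Take a $2\pi$-periodic grid of mesh at most $T_2-T_1$. For each grid point $z$, select such a point in $[z,z+T_1]$, periodically in $z$. This gives an increasing sequence $(y_j)_{j\in\Z}$ with $y_{j+m}=y_j+2\pi$ for some $m$, and $y_{j+1}-y_j\le T_2$. Fix $r>0$ so small that, for all $j$,
\begin{equation}\label{eq:r}
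100r<\min(y_{j+1}-y_j,\ T-T_2),\qquad \big|[y_j-11r,y_j+11r]\setminus\omega\big|\le\frac r{100}.
\end{equation}
All controls will be supported in the intervals $[y_j-11r,y_j+11r]$. If $\omega$ is open, we may take these inside $\omega$. For a subinterval $J$ of one of them, with $|J|=r$, put
\[
\kappa_J:=\frac{\one_{\omega\cap J}}{|\omega\cap J|},\qquad\text{so that}\qquad \int\kappa_J=1,\quad 0\le\kappa_J\le\frac2r .
\]
Finally let $T_*:=T-44r$.

A state is \emph{prepared} if it equals a constant $(p_j,0)$ on each interval $[y_j-9r,y_j+9r]$. A \emph{lateral datum from $p$ to $q$} is a pair $(\alpha,\beta)$, with $\alpha\in H^1([0,T_*];N)$ and $\beta$ an $L^2$ tangent field along $\alpha$, which equals $(p,0)$ on $[0,6r]$ and $(q,0)$ on $[T_*-6r,T_*]$. Its \emph{size} is $\|\alpha'\|_{L^2}+\|\beta\|_{L^2}$. Two lateral data are homotopic if their paths are homotopic with fixed endpoints. Maps in the solution class of Section~\ref{sec:prelim} are called \emph{admissible}.

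\begin{prop}[Preparation]\label{prop:1}
For every state $U$ there is an admissible map $\phi$ on $[0,22r]\times\T$ such that $\phi[0]=U$ and $\phi[22r]$ is prepared. The force $\tau(\phi)$ belongs to $C_tL^2_x$, vanishes for $x\notin\omega$ and at $t=22r$, and satisfies $\|\tau(\phi)\|_{L^\infty_tL^2_x}\le CE(U)^{1/2}$.
\end{prop}

\begin{prop}[Free waves in the gaps]\label{prop:2}
Let $U_0,U_1$ be homotopic prepared states, equal to $(p_j,0)$ and $(q_j,0)$ near $y_j$. There are admissible wave maps $\chi_j$ on $[0,T_*]\times[y_j+3r,y_{j+1}-3r]$, with $\chi_{j+m}(t,x+2\pi)=\chi_j(t,x)$, such that:
\begin{itemize}
\item[(a)] $\chi_j[0]=U_0$ and $\chi_j[T_*]=U_1$ on $[y_j+3r,y_{j+1}-3r]$;
\item[(b)] the traces of $(\chi_{j-1},\partial_x\chi_{j-1})$ at $x=y_j-3r$ and of $(\chi_j,\partial_x\chi_j)$ at $x=y_j+3r$ are homotopic lateral data from $p_j$ to $q_j$, of size at most $C\Lambda(U_0,U_1)$.
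\end{itemize}
\end{prop}

\begin{prop}[Crossing a strip]\label{prop:3}
Let $(\alpha_\pm,\beta_\pm)$ be homotopic lateral data from $p$ to $q$, of size at most $L$. There is an admissible map $\phi$ on $[0,T_*]\times[y_j-3r,y_j+3r]$ such that:
\begin{itemize}
\item[(a)] $(\phi,\phi_x)=(\alpha_\pm,\beta_\pm)$ at $x=y_j\pm3r$;
\item[(b)] $\phi=p$ for $t\le r$, and $\phi=q$ for $t\ge T_*-r$;
\item[(c)] $\tau(\phi)$ belongs to $C_tL^2_x$ and vanishes for $x\notin\omega$.
\end{itemize}
If $N$ is compact and $L\le M$, then moreover $\|\tau(\phi)\|_{L^\infty_tL^2_x}\le C(N,M)L$. If in addition $\pi_1(N)$ is finite, the constant does not depend on $M$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:time}(i) and Theorem~\ref{thm:cost}]
Apply Proposition~\ref{prop:1} to $U_0$. Apply it also to $U_1$ with its velocity reversed, and then reverse time. This gives a trajectory on $[0,22r]$ from $U_0$ to a prepared state $U_0'$, and a trajectory on $[T-22r,T]$ from a prepared state $U_1'$ to $U_1$. The states $U_0'$ and $U_1'$ are homotopic. The estimates \eqref{eq:energy} and \eqref{eq:vertical} below bound their energies and the lengths of the paths $t\mapsto\phi(t,x)$ in both trajectories. Hence $\Lambda(U_0',U_1')\le C\Lambda(U_0,U_1)$.

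Apply Proposition~\ref{prop:2} to $U_0',U_1'$. Fill the strips around $y_1,\dots,y_m$ by Proposition~\ref{prop:3}, and extend periodically. The pieces have the same Cauchy data on their common sides. They therefore form an admissible map on $[0,T_*]\times\T$ that joins $U_0'$ to $U_1'$. Its force vanishes for $t\le r$ and for $t\ge T_*-r$.

Concatenating the three trajectories gives an admissible map $\phi$ on $[0,T]\times\T$ from $U_0$ to $U_1$. The field $f:=\tau(\phi)$ is tangent along $\phi$, vanishes for $x\notin\omega$, and belongs to $C([0,T];L^2)$. So $\phi$ is the solution of \eqref{eq:main} with this control. The bounds in the three propositions give \eqref{eq:cost}.
\end{proof}

\subsection{Preliminaries}\label{sec:prelim}

\subsubsection{Null coordinates and admissible maps}
Set
\[
u=t+x,\qquad v=t-x,\qquad \partial_\pm=\partial_t\pm\partial_x,\qquad A=\partial_+\phi,\qquad B=\partial_-\phi .
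\]
On a compact convex polygon, $L^2_uC_v$ is the space of functions $X$ that are continuous in $v$ for almost every $u$ and satisfy $\sup_v|X|\in L^2(du)$. The space $L^2_vC_u$ is defined symmetrically. On unbounded regions we use the local versions of these spaces. Their elements have $L^2$ traces on horizontal and vertical lines, and the traces depend continuously on the line. Also
\begin{equation}\label{eq:null}
\big\|\,|X|\,|Y|\,\big\|_{L^2_{t,x}}\le\|X\|_{L^2_uC_v}\|Y\|_{L^2_vC_u}.
\end{equation}

A continuous map $\phi$ into $N$ is \emph{admissible} if, locally up to the boundary of its domain,
\[
A\in L^2_uC_v,\qquad B\in L^2_vC_u,\qquad \partial_+\partial_-\phi\in L^2 .
\]
This is the class in which the Cauchy problem is solved in \cite[Section 2]{CKX1}. By \eqref{eq:null}, the conditions can be checked in charts of $N$. For such a map, $\phi[t]$ is continuous in $H^1\times L^2$. Two admissible maps with the same Cauchy data on a common horizontal or vertical side glue to an admissible map. In a chart with Christoffel symbols $\Gamma$,
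\begin{equation}\label{eq:AB}
\tau(\phi)=\partial_+\partial_-\phi+\Gamma(\phi)(A,B)=D_-A=D_+B .
\end{equation}

\subsubsection{Basic estimates}
By \eqref{eq:AB}, along almost every characteristic,
\begin{equation}\label{eq:char}
\big|\partial_-|A|\big|\le|\tau(\phi)|,\qquad \big|\partial_+|B|\big|\le|\tau(\phi)| .
\end{equation}
We have $E=\frac12(\|A\|_{L^2}^2+\|B\|_{L^2}^2)$. Integrating \eqref{eq:char} and using Minkowski's inequality gives, for an admissible map on $[0,T_0]\times\T$,
\begin{gather}
\sup_tE(\phi[t])^{1/2}\le E(\phi[0])^{1/2}+\|\tau(\phi)\|_{L^1_tL^2_x},\label{eq:energy}\\
\sup_x\|(\phi_t,\phi_x)(\cdot,x)\|_{L^2(0,T_0)}\le C_{T_0}\big(E(\phi[0])^{1/2}+\|\tau(\phi)\|_{L^1_tL^2_x}\big).\label{eq:vertical}
\end{gather}

\subsubsection{The Cauchy problem}
The absorbing layers involve two auxiliary parallel fields. We solve the corresponding system together with \eqref{eq:main}.

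\begin{lemma}\label{lem:cauchy}
Let $a,b\in L^\infty(\R^2)$ and $h\in L^2_{\rm loc}(\R^2;\R^n)$. Let Cauchy data of locally finite energy be given on a horizontal or a vertical line. There are an admissible map $\phi$ on $\R^2$ with these data, and tangent fields $\tilde A\in L^2_uC_v$ and $\tilde B\in L^2_vC_u$ along $\phi$, such that
\begin{equation}\label{eq:system}
\tau(\phi)=a\tilde A+b\tilde B+P(\phi)h,\qquad D_-\tilde A=0,\qquad D_+\tilde B=0,
\end{equation}
and $(\tilde A,\tilde B)=(A,B)$ on the line. The solution is unique in every characteristic triangle with base on the line.
\end{lemma}

\begin{proof}
Exchanging $t$ and $x$, or reversing either variable, preserves the form of the system. So we may take the line $t=0$ and solve for $t\ge0$.

\smallskip
\noindent{\it Step 1: local solutions.} Consider a triangle $\Delta$ whose base has length $2\varrho$, with arbitrary $L^2$ data for $\tilde A$ and $\tilde B$. If $\varrho$ is small, $\phi_0$ maps the base into a single chart. There we cut off the coefficients so that they are bounded and Lipschitz. Let $X=(A,\tilde A)$ and $Y=(B,\tilde B)$, and let $F$ be the right side of the first equation in \eqref{eq:system}. We solve
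\begin{gather*}
\partial_-X=-\Gamma(\phi)(B,X)+(F,0),\qquad \partial_+Y=-\Gamma(\phi)(A,Y)+(F,0),\\
\phi(t,x)=\phi_0(x)+\frac12\int_0^t(A+B)(s,x)\,ds,
\end{gather*}
for $(\phi,X,Y)\in C^0\times L^2_uC_v\times L^2_vC_u$.

By \eqref{eq:null}, the right sides of the two transport equations are bounded and Lipschitz from bounded sets of this space into $L^2(\Delta)$. Integration along the respective characteristics maps $L^2(\Delta)$ into $L^2_uC_v$ and $L^2_vC_u$ with norm $O(\varrho^{1/2})$. The integral defining $\phi$ is at most $C\varrho^{1/2}(\|X\|+\|Y\|)$ in $C^0$. The integral equations therefore define a contraction for small $\varrho$, and the fixed point stays in the region where the coefficients were not altered. The size of $\varrho$ depends only on $\|a\|_\infty$, $\|b\|_\infty$, $\|h\|_{L^2}$, the $L^2$ norms of the data, and a compact set containing the values of $\phi_0$. The same estimates give local uniqueness.

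Since $\Gamma$ is symmetric, $\partial_-A=\partial_+B$, that is, $\partial_t(A-B)=\partial_x(A+B)$. Hence the identity $\phi_x=\frac12(A-B)$ propagates from $t=0$. Thus $A=\partial_+\phi$ and $B=\partial_-\phi$, and $\phi$ is an admissible solution.

\smallskip
\noindent{\it Step 2: continuation.} Fix a large triangle. As long as the solution exists in it, $|\tilde A|$ and $|\tilde B|$ are constant along their characteristics. This bounds $\tau(\phi)$ in $L^2$ in terms of the data. Then \eqref{eq:char} bounds $A$ in $L^2_uC_v$ and $B$ in $L^2_vC_u$. In particular $\phi$ stays within a bounded distance of its initial values. By completeness it stays in a fixed compact set. So Step~1 can be repeated with a fixed $\varrho$, the local solutions agreeing on overlaps, until the triangle is covered.
\end{proof}

By uniqueness, periodic data and coefficients give periodic solutions. The case $a=b=0$, $h=\one_\omega f$ is \eqref{eq:main}. If $h=0$ and the data are a constant $(p,0)$ on an interval, then $\phi=p$ on the two triangles with that base.

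We record how a layer acts. Suppose that $h=0$, and that $a=0$ along a segment $v=\mathrm{const}$ issued from the initial line. On this segment $D_+B=b\tilde B$ and $D_+\tilde B=0$. By uniqueness for linear differential equations,
\begin{equation}\label{eq:absorb}
B=\Big(1+\int b\,dt\Big)\tilde B .
\end{equation}
The integral is oriented and starts at the initial line. In the same way, $A=(1+\int a\,dt)\tilde A$ along a segment $u=\mathrm{const}$ on which $b=0$.

\subsection{Proof of Proposition~\ref{prop:1}}\label{sec:p1}
Let $J_j^-=[y_j-11r,y_j-10r]$ and $J_j^+=[y_j+10r,y_j+11r]$. Let $\theta:\R\to[0,1]$ be smooth, equal to $1$ for $t\le21r$ and to $0$ for $t\ge22r$. Solve \eqref{eq:system} with $\phi[0]=U$, $h=0$, and
\[
a=-\theta(t)\sum_j\kappa_{J_j^+}(x),\qquad b=-\theta(t)\sum_j\kappa_{J_j^-}(x).
\]
The fields $\tilde A,\tilde B$ belong to $C_tL^2_x$, and their $L^2(\T)$ norms are constant in time. So $\tau(\phi)$ has all the stated properties.

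Let $|x-y_j|<10r$. The segment $v=\mathrm{const}$ from the line $t=0$ to the point $(21r,x)$ crosses the whole of $J_j^-$. By \eqref{eq:r} it meets no other layer. Along it we have $a=0$ and $\int b\,dt=-1$. Hence $B(21r,x)=0$ for almost every such $x$, by \eqref{eq:absorb}. Symmetrically, $A(21r,x)=0$.

Thus $\phi[21r]$ is a constant $(p_j,0)$ on $[y_j-10r,y_j+10r]$. No force acts above this interval. By uniqueness, $\phi[22r]=(p_j,0)$ on $[y_j-9r,y_j+9r]$. \qed

\subsection{Proof of Proposition~\ref{prop:2}}\label{sec:p2}
Write $\Lambda=\Lambda(U_0,U_1)$. If $\Lambda=0$, the two states are the same constant and there is nothing to prove. Otherwise, choose a homotopy $\Phi:[0,T_*]\times\T\to N$ between the two loops, with $\ell[\Phi(\cdot,x)]\le2\Lambda$ at some point $x$. Both loops have length at most $\sqrt{2\pi}\Lambda$. So $\ell[\Phi(\cdot,x)]\le C\Lambda$ at every $x$.

Let $\psi^0,\psi^1$ be the wave maps on $\R^2$ with $\psi^0[0]=U_0$ and $\psi^1[T_*]=U_1$. Put
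\[
c_j=\frac{y_j+y_{j+1}}2,\qquad l_j=\frac{y_{j+1}-y_j}2+9r .
\]
By \eqref{eq:r}, $T_*-2l_j\ge T-T_2-62r>r$. Let $\chi_j$ be the wave map on $\R^2$ whose Cauchy data on the line $x=c_j$ are
\[
(\chi_j,\partial_x\chi_j)(t,c_j)=
\begin{cases}
(\psi^0,\psi^0_x)(t,c_j),& t\le l_j,\\
(\sigma_j(t),0),& l_j<t<T_*-l_j,\\
(\psi^1,\psi^1_x)(t,c_j),& t\ge T_*-l_j .
\end{cases}
\]
Here $\sigma_j$ is a constant speed path from $\psi^0(l_j,c_j)$ to $\psi^1(T_*-l_j,c_j)$. We choose it shortest among those for which $\chi_j(\cdot,c_j)|_{[0,T_*]}$ is homotopic to $\Phi(\cdot,c_j)$ with fixed endpoints. These choices are made periodically in $j$.

By \eqref{eq:vertical}, $\sigma_j$ has length at most $C\Lambda$. Hence $(\partial_t\chi_j,\partial_x\chi_j)(\cdot,c_j)$ has norm at most $C\Lambda$ in $L^2(-\pi,T_*+\pi)$. By \eqref{eq:char}, the same bound holds in $L^2(0,T_*)$ on every vertical line with $|x-c_j|\le\pi$.

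Uniqueness for the evolution in $x$ gives
\[
\chi_j=\psi^0\ \text{ on }\{t+|x-c_j|\le l_j\},\qquad \chi_j=\psi^1\ \text{ on }\{T_*-t+|x-c_j|\le l_j\}.
\]
This proves (a). Next, $\psi^0=p_j$ on the square $\{|t|+|x-y_j|\le9r\}$. This square lies in the first of the two regions above, both for the index $j$ and for the index $j-1$. The same holds for $\psi^1$ and $q_j$ near $(T_*,y_j)$. So the traces in (b) are lateral data from $p_j$ to $q_j$.

Finally, $\chi_j$ and $\Phi$ agree on the horizontal sides of $[0,T_*]\times[y_j,y_{j+1}]$, and their restrictions to $x=c_j$ are homotopic with fixed endpoints. The same is then true of their restrictions to every $x\in[y_j,y_{j+1}]$. Both loops are constant on $[y_j-3r,y_j+3r]$. Therefore
\[
\chi_{j-1}(\cdot,y_j-3r)\simeq\Phi(\cdot,y_j-3r)\simeq\Phi(\cdot,y_j+3r)\simeq\chi_j(\cdot,y_j+3r)
\]
with fixed endpoints. This proves (b). \qed

\subsection{Proof of Proposition~\ref{prop:3}}\label{sec:p3}
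We need two lemmas. The first provides homotopies with bounded derivatives. The second moves a force onto $\omega$ inside a small characteristic square.

\subsubsection{Homotopies between Lipschitz paths}

\begin{lemma}\label{lem:homotopy}
Let $I$ be a compact interval. Let $\gamma_0,\gamma_1:I\to N$ be $K$-Lipschitz and homotopic with fixed endpoints. They are joined by a homotopy $H(v,s)$, $(v,s)\in I\times[0,1]$, with fixed endpoints, such that $H$ and $H_s$ are Lipschitz. If $N$ is compact and $K\le M$, one can arrange that
\begin{equation}\label{eq:H}
|H_v|+|H_{vs}|+|H_{ss}|\le CK,\qquad |H_s|\le C\min(K,1),
\end{equation}
with $C=C(N,|I|,M)$. If in addition $\pi_1(N)$ is finite, $C$ does not depend on $M$.
\end{lemma}

\begin{proof}
Let $\pi_N$ be a smooth retraction of a tubular neighbourhood onto $N$. Uniformly close loops $g,g'$ are joined by $\pi_N((1-s)g+sg')$. Every loop is uniformly close to a smooth one, and a smooth contractible loop bounds a smooth disc. This gives the following fact.

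\smallskip
\noindent(F) \emph{Every contractible Lipschitz map $g:\partial[0,1]^2\to N$ has a Lipschitz extension to the square. If $N$ is compact, the Lipschitz constant of the extension can be bounded in terms of $N$ and an upper bound for $\operatorname{Lip}g$.}
\smallskip

\noindent For the second sentence, note that by the Arzel\`a--Ascoli theorem finitely many smooth loops suffice to approximate all contractible loops with a given Lipschitz bound.

By (F) there is a Lipschitz homotopy $G$ from $\gamma_0$ to $\gamma_1$ with fixed endpoints. For compact $N$ we claim that it can be chosen with
\begin{equation}\label{eq:G}
|G_v|\le CK,\qquad |G_s|\le C\min(K,1).
\end{equation}
If $K$ is below a small constant $K_0(N,|I|)$, take $G=\pi_N((1-s)\gamma_0+s\gamma_1)$. If $K_0\le K\le M$, use (F).

Suppose now that $\pi_1(N)$ is finite and $K\ge1$. Lift the two paths to the compact universal cover $\tilde N$, with the same endpoints. Cut $I$ into $\lceil K\rceil$ equal intervals. At each subdivision point, join the two lifts by a minimizing geodesic parametrized by $s\in[0,1]$. This defines $G$ on the boundaries of $\lceil K\rceil$ rectangles. After each rectangle is rescaled to the unit square, its boundary map has Lipschitz constant at most $C(|I|+\operatorname{diam}\tilde N)$. Apply (F) in $\tilde N$, undo the rescaling, and project to $N$. This gives \eqref{eq:G} with $C$ independent of $M$.

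It remains to smooth $G$ in $s$. Reparametrize it so that it is independent of $s$ for $s\le1/3$ and for $s\ge2/3$. Let $\bar G$ be its convolution in $s$ with a mollifier of width $\eps\le1/4$. We take $\eps\|G_s\|_\infty$ so small that $H=\pi_N\circ\bar G$ is defined. Then $H$ has the same boundary values as $G$, and
\begin{gather*}
|H_v|\le C\|G_v\|_\infty,\qquad |H_s|\le C\|G_s\|_\infty,\\
|H_{vs}|+|H_{ss}|\le C(\eps^{-1}+\|G_s\|_\infty)(\|G_v\|_\infty+\|G_s\|_\infty).
\end{gather*}
Under \eqref{eq:G} we can take $\eps^{-1}\le C$, and \eqref{eq:H} follows.
\end{proof}

\subsubsection{Moving the force onto $\omega$}

\begin{lemma}\label{lem:square}
For each compact set $\mathcal K\subset N$ there are $\eps_0,C_0>0$ with the following property. Let $Q=\{|t-t_0|+|x-x_0|\le\delta\}$, and assume that
\begin{equation}\label{eq:dense}
\big|[x_0-\delta,x_0+\delta]\setminus\omega\big|\le\delta/6 .
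\end{equation}
Let $\psi$ be admissible on a region containing $Q$, with $\psi(Q)\subset\mathcal K$ and
\begin{equation}\label{eq:small}
\delta\|\nabla\psi\|_{L^\infty(Q)}+\delta^2\|\tau(\psi)\|_{L^\infty(Q)}\le\eps_0 .
\end{equation}
Then there is an admissible map $\phi$, equal to $\psi$ outside $Q$, such that $\one_Q\tau(\phi)$ belongs to $C_tL^2_x$, vanishes for $x\notin\omega$, and is bounded by $C_0\|\tau(\psi)\|_{L^\infty(Q)}$.
\end{lemma}

\begin{proof}
For small $\eps_0$, the set $\psi(Q)$ lies well inside one of finitely many fixed charts, and we work in that chart. Parametrize $Q$ by $(\xi,\eta)\in[0,1]^2$, with $\partial_\xi=\delta\partial_+$ and $\partial_\eta=\delta\partial_-$. Then
\[
\psi_{\xi\eta}+\Gamma(\psi)(\psi_\xi,\psi_\eta)=\delta^2\tau(\psi)=:F,\qquad |\psi_\xi|+|\psi_\eta|+|F|\le C\eps_0 .
\]
Let $Z\subset[0,1]^2$ be the set where $x\notin\omega$. Since $x=x_0+\delta(\xi-\eta)$, condition \eqref{eq:dense} shows that every horizontal or vertical section of $Z$ has measure at most $1/6$. All norms in this proof are $L^\infty$ norms.

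\smallskip
\noindent{\it Step 1: a linear operator.} Define
\[
\Pi g=\int_0^1g\,d\eta+\int_0^1g\,d\xi-\int_0^1\!\!\int_0^1g\,d\xi\,d\eta .
\]
This is a projection of $L^\infty$ onto the closed subspace $V$ of functions $g_1(\xi)+g_2(\eta)$. Its kernel consists of the functions whose two partial integrals both vanish. We have $\|\Pi g\|\le3\|g\|$ and $\|\Pi(\one_Zg)\|\le\frac12\|g\|$. Hence the map
\[
V\to V,\qquad w\mapsto\Pi(\one_{Z^c}w)=w-\Pi(\one_Zw),
\]
has an inverse of norm at most $2$. For $g\in L^\infty$, let $w\in V$ solve $\Pi(\one_{Z^c}w)=\Pi g$, and set $\mathcal Rg=\one_{Z^c}w$. Then $\|\mathcal R\|\le6$ and $\Pi(\mathcal R-\mathrm{Id})=0$.

\smallskip
\noindent{\it Step 2: a fixed point.} For $S\in L^\infty$, put
\[
\phi=\psi+\int_0^\xi\!\!\int_0^\eta S,\qquad \mathcal G(S)=F+\Gamma(\phi)(\phi_\xi,\phi_\eta)-\Gamma(\psi)(\psi_\xi,\psi_\eta).
\]
Then $\delta^2\tau(\phi)=S+\mathcal G(S)$ and $\mathcal G(0)=F$. On the ball $\|S\|\le14\|F\|$, the map $\mathcal G$ is $C\eps_0$-Lipschitz. For small $\eps_0$ we therefore have $\|\mathcal G(S)\|\le2\|F\|$ there, and $S\mapsto(\mathcal R-\mathrm{Id})\mathcal G(S)$ is a contraction of this ball. Its fixed point satisfies
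\[
\Pi S=0,\qquad \delta^2\tau(\phi)=\mathcal R\mathcal G(S),\qquad \|\mathcal R\mathcal G(S)\|\le12\|F\| .
\]

Extend $S$ by zero to the plane. Since both partial integrals of $S$ vanish, $\int_{-\infty}^\xi\int_{-\infty}^\eta S$ vanishes outside $Q$. So $\phi$, extended by $\psi$, is admissible.

In the chart, $\one_Q\tau(\phi)$ has the form $\one_Q\one_\omega(x)\big(g_1(t+x)+g_2(t-x)\big)$ with $g_1,g_2$ bounded. This is continuous in $t$ with values in $L^2_x$, because translations are continuous in $L^2$. Multiplication by the differential of the parametrization at the continuous map $\phi$ preserves this property.
\end{proof}

\subsubsection{Construction in the strip}
Translate so that $y_j=0$. Extend the two lateral data by $(p,0)$ for $t<0$ and by $(q,0)$ for $t>T_*$. We construct $\phi$ on $\R\times[-3r,3r]$ in three steps.

\smallskip
\noindent{\it Step 1: reduction to Lipschitz travelling waves.} On $J_1=[-3r,-2r]$, solve \eqref{eq:system} from the line $x=-3r$, with data $(\alpha_-,\beta_-)$ and
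\[
a=0,\qquad b=-\kappa_{J_1}(x),\qquad h=0 .
\]
Along $v=\mathrm{const}$ we have $dt=dx$. So \eqref{eq:absorb} gives $B=0$ on $x=-2r$. By \eqref{eq:char}, the function $A_1=A(\cdot,-2r)$ satisfies $\|A_1\|_{L^2(\R)}\le CL$.

On $J_2=[-2r,-r]$, solve \eqref{eq:system} anew from the line $x=-2r$, with the Cauchy data just obtained and
\[
a=\kappa_{J_2}(x),\qquad b=0,\qquad h=0 .
\]
Along $u=\mathrm{const}$ we have $dt=-dx$. So $A=0$ on $x=-r$. In this layer $|\tilde A|(t,x)=|A_1|(t+x+2r)$, and $B$ vanishes on its left side. Thus \eqref{eq:char} gives
\[
|B|(t,-r)\le\int_{J_2}\kappa_{J_2}(x)\,|A_1|(t+2x+3r)\,dx\le\|\kappa_{J_2}\|_{L^2}\|A_1\|_{L^2}\le CL .
\]
Consequently the Cauchy data on $x=-r$ are those of a travelling wave $\gamma_0(t-x)$, where $\gamma_0$ is $CL$-Lipschitz.

Now start from $(\alpha_+,\beta_+)$ on $x=3r$ and solve towards the left. Use $(a,b)=(0,\kappa_{[2r,3r]})$ in the first layer and $(a,b)=(-\kappa_{[r,2r]},0)$ in the second. The same computation shows that the data on $x=r$ are those of a wave $\gamma_1(t-x)$, where $\gamma_1$ is $CL$-Lipschitz.

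In each of the four layers, $\tau(\phi)$ is $\pm\kappa_J$ times one of the parallel fields. It therefore vanishes for $x\notin\omega$ and belongs to $C_tL^2_x$, with norm at most $CL$.

By finite speed of propagation, in these layers $\phi=p$ for $t\le4r$ and $\phi=q$ for $t\ge T_*-4r$. Hence $\gamma_0$ and $\gamma_1$ both equal $p$ for $v\le3r$ and $q$ for $v\ge T_*-3r$. The map $\phi$ itself deforms $\alpha_-$ into a translate of $\gamma_0$, and $\alpha_+$ into a translate of $\gamma_1$, keeping the ends fixed. So $\gamma_0$ and $\gamma_1$ are homotopic with fixed endpoints on $I=[3r,T_*-3r]$.

\smallskip
\noindent{\it Step 2: joining the two waves.} Let $H$ be given by Lemma~\ref{lem:homotopy} with $K=CL$, and extend it by $p$ and $q$ for $v\notin I$. Let $\mathcal K$ be its image, or $\mathcal K=N$ if $N$ is compact. Put
\[
W=\|H_s\|_\infty,\qquad K_1=W+\|H_v\|_\infty+\|H_{vs}\|_\infty+\|H_{ss}\|_\infty .
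\]
Let $\delta=r/\nu$, where the integer $\nu\ge5$ is fixed below. Call an integer $i\in[-\nu+2,\nu-3]$ \emph{good} if
\[
\big|[(i-1)\delta,(i+2)\delta]\setminus\omega\big|\le\delta/6 .
\]
These intervals lie in $(-r,r)$ and cover almost every point at most three times. By \eqref{eq:r}, at most $3(r/100)/(\delta/6)=0.18\,\nu$ indices are not good. So the number $\nu'$ of good indices is at least $2\nu-4-0.18\,\nu\ge\nu$.

Fix $\zeta\in C_c^\infty(0,1)$ with $\zeta\ge0$ and $\int\zeta=1$. Define $s:[-r,r]\to[0,1]$ by
\[
s(-r)=0,\qquad s'(x)=\frac1{\nu'\delta}\sum_{i\text{ good}}\zeta\Big(\frac x\delta-i\Big).
\]
Then $s=0$ near $-r$ and $s=1$ near $r$. Since $\nu'\delta\ge r$, we have $|s'|\le C$ and $|s''|\le C/\delta$. On $\R\times[-r,r]$ set
\[
\psi(t,x)=H(t-x,s(x)).
\]
This map equals $\gamma_0(t-x)$ near $x=-r$ and $\gamma_1(t-x)$ near $x=r$. It equals $p$ for $t\le2r$ and $q$ for $t\ge T_*-2r$. Moreover,
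\[
\partial_+\psi=H_ss',\qquad \partial_-\partial_+\psi=2H_{vs}s'-H_{ss}(s')^2-H_ss'' .
\]
Thus $\psi$ is admissible, and $\tau(\psi)$ vanishes unless $x\in(i\delta,(i+1)\delta)$ for a good $i$. With constants independent of $\delta$,
\begin{equation}\label{eq:psi}
|\nabla\psi|\le CK_1,\qquad |\tau(\psi)|\le C(K_1+W/\delta).
\end{equation}
Since $W\le K_1$ and $\delta\le r$, the left side of \eqref{eq:small} is at most $C_1\delta K_1$, with $C_1$ independent of $\delta$. Let $\nu\ge5$ be the least integer for which $C_1\delta K_1\le\eps_0(\mathcal K)$. Then
\begin{equation}\label{eq:delta}
1/\delta\le C(\mathcal K)(1+K_1).
\end{equation}

\smallskip
\noindent{\it Step 3: correction on small squares.} The squares
\[
\{|t-i'\delta|+|x-i\delta|\le\delta\},\qquad i+i'\text{ even},
\]
tile the plane. The force $\tau(\psi)$ is nonzero on only finitely many of them. For each of these, $i$ or $i-1$ is good. Such a square therefore lies in $\{|x|<r\}$ and satisfies \eqref{eq:dense}. It has height $2\delta<r$, so it also lies in $\{r<t<T_*-r\}$.

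Apply Lemma~\ref{lem:square} to these squares one after another. Their interiors are disjoint, so each application leaves the other squares unchanged. We obtain an admissible map $\phi$ on $\R\times[-r,r]$ that agrees with $\psi$ near $x=\pm r$, for $t\le r$, and for $t\ge T_*-r$. Its force belongs to $C_tL^2_x$ and vanishes for $x\notin\omega$. Together with the four layers of Step~1, this proves (a)--(c).

If $N$ is compact, \eqref{eq:H} gives $K_1\le CL$ and $W\le C\min(L,1)$. By Lemma~\ref{lem:square}, \eqref{eq:psi} and \eqref{eq:delta}, on $\R\times[-r,r]$ we have
\[
|\tau(\phi)|\le C\big(K_1+W(1+K_1)\big)\le C\big(L+\min(L,1)(1+L)\big)\le CL .
\]
The constants depend on $M$ only through Lemma~\ref{lem:homotopy}. This completes the proof of Proposition~\ref{prop:3}. \qed

\section{Optimality of the time and of the cost}

\subsection{Proof of Theorem~\ref{thm:time}(ii)}
By periodicity and compactness, the supremum defining $T_\omega$ is attained. So if $T\le T_\omega$, there is an interval $[c-T/2,c+T/2]$ that meets $\omega$ in a null set. Suppose that $\phi$ solves \eqref{eq:main}, with $\phi[0]=(p,0)$ and $\phi[T]=(q,0)$. Above this interval, $\phi$ is a free wave map. Uniqueness in the triangle with base on $t=0$ gives $\phi(T/2,c)=p$. Uniqueness in the triangle with base on $t=T$ gives $\phi(T/2,c)=q$. Hence $p=q$. \qed

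\subsection{Proof of Theorem~\ref{thm:lower}}
For (i), estimate \eqref{eq:energy} bounds $E(U_1)^{1/2}$ by $\|f\|_{L^1_tL^2_x}$. The solution is itself a homotopy between the two loops. So \eqref{eq:vertical} gives $d(U_0,U_1)\le C_T\|f\|_{L^1_tL^2_x}$.

For (ii), equip $\R^3$ with the metric
\[
dX^2+dY^2+(dZ-X\,dY)^2 .
\]
Let $N$ be its quotient by the isometries
\[
(X,Y,Z)\mapsto(X+i_1,\ Y+i_2,\ Z+i_1Y+i_3),\qquad i_1,i_2,i_3\in\Z .
\]
This is the compact Heisenberg nilmanifold. In $\R^3$, consider the curve $\gamma_R$ given by
\[
X=R\sin x,\qquad Y=R\sin2x,\qquad Z=\int_0^xXY'\,dx' .
\]
It is closed, because $\int_\T\sin x\cos2x\,dx=0$. Let $U_0$ and $U_R$ be the projections to $N$ of the states $(0,0)$ and $(\gamma_R,0)$. Then $E(U_R)=5\pi R^2$. The homotopy $s\gamma_R$ fixes the point $\gamma_R(0)=0$, so $d(U_0,U_R)=0$. Hence $\Lambda(U_0,U_R)=\sqrt{5\pi}\,R$.

The form $\lambda=X\,dZ-\frac12X^2\,dY$ has differential $d\lambda=dX\wedge(dZ-X\,dY)$, which has norm one. Also
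\[
\int_{\gamma_R}\lambda=\frac12\int_\T X^2Y'\,dx=R^3\int_\T\sin^2x\cos2x\,dx=-\frac\pi2R^3 .
\]
A trajectory from $U_0$ to $U_R$ lifts to a map $\phi:[0,T]\times\T\to\R^3$ such that $\phi(0,\cdot)$ is constant and $\phi(T,\cdot)=\gamma_R$. Stokes' formula applies to it, after mollification in $x$. Together with \eqref{eq:energy}, it gives
\[
\frac\pi2R^3\le\int_0^T\!\!\int_\T|\phi_t|\,|\phi_x|\,dx\,dt\le\frac12\int_0^TE(\phi[t])\,dt\le\frac T2\|f\|_{L^1_tL^2_x}^2 .
\]
This is the claimed bound. \qed

\end{document}
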